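# The Rasmussen invariants are linearly independent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Ozsváth–Szabó invariant $\tau$, the $\mathfrak{sl}_N$ concordance invariants for all $N\ge2$, and the Rasmussen invariants in all prime characteristics are linearly independent. We also determine which values the Rasmussen invariants over different fields can take simultaneously. This proves conjectures of Lewark and of Schütz and answers a question of Lipshitz and Sarkar.

## 1. Introduction

For $N\ge2$, let $s_N$ be the $\mathfrak{sl}_N$ concordance invariant of Wu and Lobb [Wu, Lo]. For $p$ prime or zero, let $s^{(p)}$ be Rasmussen's invariant in characteristic $p$, so that $s^{(0)}=s_2$. We take $\tau$ with $\mathbb F_2$ coefficients.

We normalize so that each of $2\tau$, $s_N$, $s^{(p)}$ is a *slice-torus invariant*. This means a homomorphism $\nu$ from the smooth concordance group $\mathcal C$ to $\mathbb R$ with $\nu\le 2g_4$, with equality on positive torus knots. Such a $\nu$ has three standard properties (see [Le]):

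- It changes by at most $b$ under a connected cobordism with $b$ bands.
- It does not increase when a positive crossing is made negative.
- It satisfies $\nu(\hat\beta)\ge e(\beta)-n+1$ for an $n$-braid $\beta$ of exponent sum $e(\beta)$.

### Previous results

Hedden and Ording [HO] showed that $2\tau\ne s_2$. Lewark [Le] showed, using a computer, that $\tau,s_2,s_3,s_N$ are independent for each fixed $N\ge4$. He conjectured that $\tau$ and all the $s_N$ are independent.

Seed found a knot with $s^{(2)}\neq s^{(0)}$ (see [LS]), and Lewark and Zibrowius found one with $s^{(3)}\ne s^{(0)}$ (see [LZ]). To my knowledge, dependence on the characteristic was known only for a few small primes, none beyond $7$.

Lipshitz and Sarkar [LS, Question 6.2] asked for the joint image of the $s^{(p)}$. Schütz [Sc] proved that each knot has $s^{(p)}=s^{(0)}$ for almost all $p$. He conjectured that there is no other constraint [Sc, Conjecture 1.3]. The corresponding statement holds for abstract knot-like chain complexes (see [Li]), so the difficulty is realization by knots.

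### New results

**Main Theorem.**

1. The homomorphisms $\tau$, $s_N$ ($N\ge2$) and $s^{(p)}$ ($p$ prime) are linearly independent over $\mathbb R$.
2. The homomorphism
$$\tfrac12\big(s^{(0)},(s^{(p)}-s^{(0)})_p\big):\ \mathcal C\to\mathbb Z\oplus\bigoplus_{p\text{ prime}}\mathbb Z$$
is surjective.

This follows from two constructions.

**Theorem A.** Fix $n\ge3$. Let $k$ be sufficiently large, let $2l>(n-1)(nk+1)$, and let $K$ be the closure of
$$\beta=(\sigma_1\cdots\sigma_{n-1})^{nk+1}\sigma_1^{-2l}.$$
Then $s_N(K)=e(\beta)-n+1$ if and only if $N<n$. Moreover $2\tau(K)=s^{(p)}(K)=e(\beta)-n+1$ for all $p$.

**Theorem B.** For each odd prime $p$ there is a twisted Whitehead double $K_p$ with $s^{(p)}(K_p)=0$, with $\tau(K_p)=1$, and with $s^{(p')}(K_p)=2$ in every characteristic $p'\neq p$.

### Related work

Pardon [Pa] observed that one should use the filtration and cobordism maps on the Lee classes of *all* orientations of a link. Our proofs have two points of contact with his work.

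Theorem A uses bigraded $\mathfrak{sl}_N$ maps that resemble his two crossing-change maps [Pa, §4.1]. One is supported where the two strands have equal colours, and the other where they differ. Theorem B uses the Khovanov homology of $T(2n,2n)$, whose Lee filtration was conjectured in [Pa, §5.2] and determined by Ren [Re]. We orient this link with $n$ strands each way, and use the extreme class belonging to the orientations with $n+1$ strands one way.

Several ideas are borrowed. The two crossing-change maps are eigenmaps in the sense of Elias and Hogancamp [EH]. The threshold $N=n$ was suggested by the conjectural models in [GOR, GNR]. Lemma 3.3 is Rozansky's twisting argument [Ro]. Whitehead doubles are suggested by the examples of Lewark and Zibrowius, which are doubles of $T(p,p+1)$. We use different companions and prove nothing about theirs.

**Conventions.** A dot has quantum degree $-2$. The shift $\{q\}$ raises quantum degree by $q$, and $[-j]$ raises homological degree by $j$. Maps have bidegree $(0,0)$ after the displayed shifts.

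## 2. Varying $N$

### 2.1 Background

We use $\mathfrak{gl}_N$ webs and foams over $\mathbb C[h]$, with $\deg h=-2$ and dot relation $x^N=h^N$ [QR, RW, ETW]. Let $\mathbb 1$ be the web of $n$ parallel strands, and let $B_i$ be the dumbbell web on strands $i,i+1$. Let $\mathcal F$ be the full monoidal subcategory they generate, closed under sums, shifts and summands.

We identify a braid with its complex in the homotopy category of $\mathcal F$:
$$\sigma_i=[\mathbb 1\to B_i\{1\}],\qquad \sigma_i^{-1}=[B_i\{-1\}\to\mathbb 1],$$
with $\mathbb 1$ in degree $0$. The complex of $\hat\beta$ is the closure of this complex, shifted by $\{(N-1)e(\beta)\}$. We use the following standard facts from these references and [MV].

**(F1)** There is a monoidal functor from Soergel bimodules for $S_n$ to $\mathcal F$ taking Rouquier complexes to braid complexes. It takes $B_{w_0}$ to a web with an edge labelled $n$, which is zero if $N<n$.

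**(F2)** $\operatorname{Hom}(W,\mathbb 1)$ is the $\mathbb C[h]$-dual of the state space of the closure $\hat W$. The pairing closes up the foam and applies the counit to the $n$ circles.

**(F3)** Let $N\ge n$, and let $\Lambda$ be the quotient of $\mathbb C[x_1,\dots,x_n]$ by the symmetric polynomials without constant term. There is a monoidal functor from $\mathcal F$ to $\Lambda$-bimodules whose composite with (F1) is reduction modulo those polynomials.

To obtain (F3), let $\mathcal F$ act on sums of copies of the tree web that splits an $n$-edge into $n$ strands. The endomorphism ring of this tree is the equivariant cohomology of $Fl(1,2,\dots,n;N)$. The digon relation identifies the action of $B_i$ with its Soergel bimodule. Now kill $h$ and the decorations of the $n$-edge.

Setting $h=1$ and giving all strands the colour $x=1$ defines a monoidal functor $\pi$ to vector spaces, with $\pi(B_i)=0$. Thus $\pi(\beta)=\mathbb C$ for every braid. Call a map $f$ between braids *local* if $\pi(f)\ne0$.

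For a positive braid $\gamma$, projection to degree $0$ is a local map $\lambda_\gamma:\gamma\to\mathbb 1$. Every map $\gamma\to\mathbb 1$ is a scalar multiple of $\lambda_\gamma$, because the degree-zero endomorphisms of $\mathbb 1$ are scalars.

**Lemma 2.1.** If $\hat\beta$ is a knot, then $s_N(\hat\beta)=e(\beta)-n+1$ if and only if there is a local map $\beta\to\mathbb 1$.

*Proof.* Label every circle of the oriented resolution by $(x^N-h^N)/(x-h)$. This gives a cycle $\psi$ of degree $(N-1)(e(\beta)-n)$.

At $h=1$, its class is one of Gornik's $N$ basis classes [Go]. The filtered symmetry $x\mapsto e^{2\pi i/N}x$ permutes these classes transitively, up to scalars. So each has the lowest filtration degree, which is $(N-1)(s_N-1)$ by [Lo].

The equality therefore holds exactly when $[\psi]$ is not divisible by $h$ modulo torsion. Since $\mathbb C[h]$ is a principal ideal domain, this means that some homogeneous chain map to $\mathbb C[h]$ sends $\psi$ to a nonzero constant. By (F2), such a functional is a map $f:\beta\to\mathbb 1$, and its value on $\psi$ is $\pm\pi(f)$. ∎

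### 2.2 The case $N<n$

Let $\Delta$ be the positive half twist.

**Proposition 2.2.** If $N<n$ and $k$ is sufficiently large, then for every $l\ge0$ there is a local map $\Delta^{2k}\to\sigma_1^l$.

*Proof.* **Step 1: the second crossing-change map.** In Soergel bimodules,
$$\sigma_1^2\simeq[\mathbb 1\to B_1\{1\}\xrightarrow{x_1\otimes1-1\otimes x_1}B_1\{3\}].$$
Multiplication on the last term defines $\mu:\sigma_1^2\to\mathbb 1[-2]\{4\}$.

The cone of $\mu$ is a bounded exact complex of bimodules. These are free as right modules, and the invariants of the transposition $(12)$ act centrally. So the cone is contractible once the left action is restricted to those invariants. Hence $1_{B_1}\otimes\mu$ is a homotopy equivalence. By (F1), the same holds in $\mathcal F$.

**Step 2: a product of conjugates of $\mu$ vanishes.** Put $r=\binom n2$. Consider the degree-$r$ term of the minimal Rouquier complex of $\Delta$. It is a summand of a shift of $B_{i_1}\cdots B_{i_r}$ for every reduced word of $w_0$, and the last letter $i_r$ can be chosen freely. So each of its indecomposable summands $B_w$ has every simple reflection as a right descent, which forces $w=w_0$.

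By (F1), $\Delta$ is equivalent over $\mathcal F$ to a complex in degrees less than $r$. Consequently every map $\Delta^2\to\mathbb 1[-2r]\{4r\}$ is zero.

For maps $\phi,\psi$ from braids to shifts of $\mathbb 1$, write $\phi\psi=\phi\otimes\psi$ and ${}^\gamma\phi=1_\gamma\otimes\phi\otimes1_{\gamma^{-1}}$. The full twist is a product of $r$ conjugates of $\sigma_1^2$:
$$\Delta^2=\prod_{a=1}^r\gamma_a\sigma_1^2\gamma_a^{-1}.$$
We may take each $\gamma_a$ positive, by multiplying it by a power of $\Delta^2$. We conclude that
$$\prod_{a=1}^r{}^{\gamma_a}\mu=0.\tag{1}$$

**Step 3: removing the conjugations.** Write $\doteq$ for equality up to an isomorphism of sources. If $\phi$ has source $\alpha$, then
$$\phi\psi\doteq({}^\alpha\psi)\,\phi,\tag{2}$$
since both sides are identified with $\phi\circ(1_\alpha\otimes\psi)$. In particular, a local map can be moved to the left past any factor. It stays local, and that factor is unchanged.

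By (2) we also have
$$\prod_a(\lambda_{\gamma_a}\mu)\doteq\prod_a({}^{\gamma_a}\mu\,\lambda_{\gamma_a}).$$
Move all local maps to the left on both sides. The right side vanishes by (1). We obtain a braid $\alpha$ and a local map $\lambda:\alpha\to\mathbb 1$ with
$$\lambda\otimes\mu^{\otimes r}=0.$$

**Step 4: lifting.** Let $\iota:\mathbb 1\to Q$ be the map to the cone of $\lambda_{\sigma_1^l}:\sigma_1^l\to\mathbb 1$. The complex $Q$ is equivalent to a bounded complex of sums of shifts of $B_1$. By Step 1, $1_Q\otimes\mu^{\otimes r}$ is an equivalence. But
$$(1_Q\otimes\mu^{\otimes r})\circ\big((\iota\circ\lambda)\otimes1_{\sigma_1^{2r}}\big)=\iota\circ(\lambda\otimes\mu^{\otimes r})=0.$$
Since $\sigma_1^{2r}$ is invertible, $\iota\circ\lambda=0$. Thus $\lambda$ lifts to a map $\alpha\to\sigma_1^l$, which is necessarily local.

The braid $\alpha$ does not depend on $l$. For large $k$, the braid $\Delta^{2k}\alpha^{-1}$ is positive, and this gives a local map $\Delta^{2k}\to\alpha$. Compose the two maps. ∎

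### 2.3 The case $N\ge n$

**Proposition 2.3.** If $N\ge n$, $\gamma$ is a positive braid, and $l>e(\gamma)$, then there is no local map $\gamma\to\sigma_1^l$.

*Proof.* Apply (F3) and tensor with the trivial $\Lambda$-module $\mathbb C$. This gives a functor $\Phi$ to the derived category of $\Lambda$-modules. We ignore quantum shifts.

We have $\Phi(\sigma_i)=[\mathbb C\hookrightarrow E_i]\cong\mathbb C[-1]$. Here $E_i=\mathbb C[\epsilon]/\epsilon^2$, with $x_i=-x_{i+1}=\epsilon$ and the other variables acting by zero. Thus $\Phi(\lambda_{\sigma_i})$ is, up to sign, the class of this extension:
$$v_i=\mathbf e_i-\mathbf e_{i+1}\in V:=\Big\{v\in\mathbb C^n:\sum v_j=0\Big\}=\operatorname{Ext}^1_\Lambda(\mathbb C,\mathbb C).$$
The bimodules involved are free on each side. So for $\gamma=\sigma_{i_1}\cdots\sigma_{i_e}$, induction gives $\Phi(\gamma)\cong\mathbb C[-e]$. Factoring $\lambda_\gamma$ by removing one letter at a time shows that $\Phi(\lambda_\gamma)$ is a nonzero multiple of a Yoneda product of the classes $v_{i_j}$.

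The subalgebra of $\operatorname{Ext}_\Lambda(\mathbb C,\mathbb C)$ generated by $V$ is the dual of the quadratic part of $\Lambda$ [PP, Chapter 1, §3]. The quadratic relations of $\Lambda$ are the commutators and $\sum x_i^2$. The dual is therefore $T(V)$ modulo the traceless symmetric 2-tensors. This algebra maps to the Clifford algebra of $V$, where each $v_i$ is invertible. Hence $\Phi(\lambda_\gamma)\neq0$.

If $f:\gamma\to\sigma_1^l$ were local, then $\lambda_{\sigma_1^l}\circ f$ would be a nonzero multiple of $\lambda_\gamma$. But $\Phi(f)\in\operatorname{Ext}_\Lambda^{e-l}(\mathbb C,\mathbb C)=0$, a contradiction. ∎

### 2.4 Proof of Theorem A

Write $\beta=\gamma\sigma_1^{-2l}$, where $\gamma=\sigma_1\cdots\sigma_{n-1}\Delta^{2k}$. Its closure is a knot. Local maps $\beta\to\mathbb 1$ correspond to local maps $\gamma\to\sigma_1^{2l}$, and there is a local map $\gamma\to\Delta^{2k}$. The assertion about $s_N$ now follows from Lemma 2.1 and Propositions 2.2 and 2.3.

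Let $\nu$ be $2\tau$ or $s^{(p)}$. Consider the 3-braid $\beta_3=\sigma_1\sigma_2\Delta_3^2\sigma_1^{-2l}$, which is conjugate to $\Delta_3^2\sigma_1\sigma_2^{-(2l-1)}$. For $a\ge1$, the closure of $\Delta_3^2\sigma_1\sigma_2^{-a}$ is quasi-alternating [Ba, Theorem 8.6] and has signature $a-5$ [Er]. On quasi-alternating knots, $\nu$ equals minus the signature [MO]. Hence
$$\nu(\hat\beta_3)=6-2l=e(\beta_3)-2.$$
The braid $\beta$ arises from $\beta_3$ by $n-3$ positive stabilizations followed by insertions of positive crossings. Each insertion is one band, so $\nu(K)\le e(\beta)-n+1$. The reverse inequality holds for every slice-torus invariant. ∎

## 3. Varying the characteristic

### 3.1 Doubled tangles and bimodules

Let $R=\mathbb Z[h,t]$ and $A=R[x]/(x^2-hx-t)$, with $\deg1=0$, $\deg h=-2$ and $\deg t=-4$. We use Bar-Natan's dotted cobordism category for this Frobenius algebra [BN, Kh]. A circle is assigned $A\{1\}$.

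Working *in characteristic $p$* means changing base to $\mathbb F[t]$ (with $h=0$) if $p\ne2$, and to $\mathbb F[h]$ (with $t=0$) if $p=2$. Here $\mathbb F$ is the prime field. Then $s^{(p)}(K)+1$ is the largest quantum degree of a non-torsion homology class.

Let $F=A\otimes_RA$, with variables $x,y$, and put $D=x-y$ and $D'=x+y-h$. The $F$-module $A$ has the periodic free resolution
$$\cdots\to F\{-4\}\xrightarrow{D'}F\{-2\}\xrightarrow{D}F\to A.\tag{3}$$

A *bottom tangle* $T$ consists of $n$ framed oriented arcs in a half-space, the $i$th running from boundary point $2i-1$ to point $2i$. Closing each arc separately gives a framed link, the *closure* of $T$. We identify one-arc bottom tangles with framed knots. We use two operations:

- $T_I$ is the subtangle formed by the arcs in a subset $I$.
- $T^\#$ is the framed knot obtained by joining point $2i$ to point $2i+1$ for all $i<n$.

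Replace each arc by the two oppositely oriented edges of its framing ribbon, and let $[T]$ be the complex of the resulting tangle. Its endpoints form $n$ blocks of four.

On one block there are two crossingless matchings, $o=(14)(23)$ and $c=(12)(34)$. Write $S$ for either saddle between them, and $D$ for the difference of the dots on the two arcs of either matching. Then $SD=DS=0$, and $S^2=D'$ on $c$.

A matching of all $4n$ points is *split* if it has the form $a=(a_1,\dots,a_n)\in\{o,c\}^n$. Let $|a|$ be the number of entries equal to $c$. Write $\mathbf o$ and $\mathbf c$ for the two constant sequences.

The complex $\operatorname{Hom}(a,[T])\{2n\}$ is the Khovanov complex of the doubled tangle closed by $a$. Closing a block by $o$ gives the double of that component. Closing it by $c$ turns the ribbon into a disc, and so gives a split unknot.

Define
$$M(T)=\operatorname{Hom}(\mathbf c,[T])\{n\}.$$
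Dots $x_i,y_i$ at the first and last points of each block make this a complex of $F^{\otimes n}$-modules. The same formula defines $M$ on any complex of matchings.

The link underlying $M(T)$ is an unlink. Sliding a dot through a crossing replaces $x$ by $h-x$ up to homotopy, and the strand from $x_i$ to $y_i$ passes through an even number of crossings. So $x_i=y_i$ on homology, and
$$M(T)\cong A^{\otimes n}\quad\text{in the derived category of }F^{\otimes n}.\tag{4}$$
Over $R$, this isomorphism is unique up to sign.

For framed knots, the connected sum formula gives $M(J\#J')=M(J)\otimes_AM(J')$. The mirror $\bar J$ has $M(\bar J)=M(J)^*$, the $R$-dual shifted so that $A^*=A$.

Write $M\preceq M'$ if there is a *chain map* of $F$-modules $M\to M'$ that is a quasi-isomorphism. Our complexes are bounded and free over $A$ on each side. So tensor products preserve $\preceq$, and duality reverses it.

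Let $U_f$ be the unknot with framing $f$. The double of $U_{-1}$ has a diagram with two positive crossings. Delooping gives, in degrees $0,1,2$,
$$[U_{-1}]\simeq[c\{1\}\xrightarrow Dc\{3\}\xrightarrow So\{4\}].\tag{5}$$
Thus
$$M(U_{-1})\simeq Y:=[F\{2\}\xrightarrow DF\{4\}\to A\{4\}].$$
Since $U_{-1}\#U_1=U_0$, there is a homotopy equivalence $Y\otimes_AY^*\simeq A$.

Let $W^\pm(J)$ be the positively or negatively clasped Whitehead double of a framed knot $J$, twisted according to the framing.

**Lemma 3.1.** In characteristic $p$:

1. If $Y\preceq M(J)$, then $s^{(p)}(W^+(J))=2$.
2. If $M(J)\preceq Y^*$, then $s^{(p)}(W^+(J))=0$.

*Proof.* (1) Put $X_a=\operatorname{Hom}(a,[J])\{2\}$, so that $X_c=M(J)\{1\}$. The complex of the clasp is (5) with $o$ and $c$ exchanged. Hence $W^+(J)$ has complex
$$\operatorname{Tot}\big[X_o\{1\}\xrightarrow DX_o\{3\}\xrightarrow SX_c\{4\}\big].$$
Let $v\in X_c$ be the image of $1\in Y^0$. It has quantum degree $3$, the element $dv$ is a multiple of $D$, and $D'v$ generates $H(X_c)$.

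Since $SD=DS=0$, the element $(Sv,0,0)$ is a cycle of quantum degree $3$. Projecting to $X_o$ and applying $S$ sends it to $D'v$, so it is non-torsion. Thus $s^{(p)}\ge2$. Equality holds because the genus is at most one.

(2) By duality, $Y\preceq M(\bar J)$. Part (1) then gives $s^{(p)}(W^-(J))=-2$. The knots $W^\pm(J)$ are related by two bands, so $s^{(p)}(W^+(J))\le0$. Changing a positive clasp crossing unknots $W^+(J)$, which gives the reverse inequality. ∎

### 3.2 A Hochschild class

Work over $R$. Let $\chi\in\operatorname{Ext}_F^{2}(A\{4\},A)$ be the class of the extension
$$0\to A\xrightarrow{D'}F\{2\}\xrightarrow DF\{4\}\to A\{4\}\to0.$$
We claim that the Hochschild cohomology of $A^{\otimes n}$ in this bidegree $(2,4)$ is $\bigoplus_i\mathbb Z\chi_i$, where $\chi_i$ is $\chi$ in the $i$th factor.

To see this, use the tensor power of (3). The cochains in bidegree $(2,4)$ are spanned over $\mathbb Z$ by the $\chi_i$ and the products $\zeta_i\zeta_j$ with $i<j$. Here $\zeta_i$ has bidegree $(1,2)$ and $d\zeta_i=(2x_i-h)\chi_i$. The coboundaries of the $\zeta_i\zeta_j$ are independent, and there are no cochains in bidegree $(1,4)$. This proves the claim.

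A class $z\in H^{2,4}\operatorname{Hom}(\mathbf o,[T])$ is a map $\mathbf o[-2]\{4\}\to[T]$. Applying $M$ and (4) gives a class
$$\rho(z)=\sum_i\varepsilon_i\chi_i,\qquad\varepsilon_i\in\mathbb Z,$$
defined up to an overall sign.

The planar operation $\#$ takes $\mathbf o$ to $o$. So it turns $z$ into a class $z^\#$ for $T^\#$.

Closing the blocks outside $I$ by $c$ turns $z$ into a map
$$\mathbf o[-2]\{4\}\otimes A^{\otimes(n-|I|)}\to[T_I]\otimes A^{\otimes(n-|I|)}.$$
Let $z_I$ be its component from $1$ to $1$ in the monomial basis. Equivalently, apply the saddles in the blocks outside $I$ to $z$ and take the coefficient of $1$.

**Lemma 3.2.**

1. $\rho(z_I)=\pm\sum_{i\in I}\varepsilon_i\chi_i$.
2. $\rho(z^\#)=\pm(\sum_i\varepsilon_i)\chi$.
3. If $T=U_{-1}$ and $z$ is a generator, then $\rho(z)=\pm\chi$.

*Proof.* (1) Restrict scalars to the factors of $F^{\otimes n}$ indexed by $I$. For $i\in I$, the class $\chi_i$ becomes $\chi_i\otimes\mathrm{id}$. For $i\notin I$ it becomes zero, because $A$ is free over $R$. Now take the stated component.

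(2) Let $G$ be the functor of quotienting by all $y_i-x_{i+1}$, and let $LG$ be its derived functor. It takes an external product $M_1\boxtimes\cdots\boxtimes M_n$ to $M_1\otimes_A^L\cdots\otimes^L_AM_n$. In particular, $LG(A^{\otimes n})=A$ and $LG(\chi_i)=\chi$.

The $n-1$ saddles joining adjacent blocks give a map $M(T)\to M(T^\#)$, natural in the complex $[T]$. This map kills each $y_i-x_{i+1}$. It therefore induces a natural map $LG(M(T))\to M(T^\#)$.

For any bottom tangle, including the trivial one $\mathbf o$, these saddles join $n$ disjoint discs into one disc. On homology they give the multiplication $A^{\otimes n}\to A$, up to sign. So the natural map is an isomorphism for both the source and the target of $z$. It follows that $\rho(z^\#)=\pm LG(\rho(z))$.

(3) The generator is the inclusion of the last term of (5). It induces the inclusion $A[-2]\{4\}\to Y$, which represents $\pm\chi$. ∎

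### 3.3 Torus links

Let $L_r$ be the torus link $T(2r,2r)$ with $r$ components reversed. For $j\ge0$ put
$$b(j)=2\lfloor j/2\rfloor+2\big\lfloor\sqrt{j/2}\big\rfloor.$$
The following is [Re, Theorem 2.1(1) and Corollary 2.2], after the shift by $(2r^2,6r^2)$ caused by the change of orientation.

**Ren's theorem.** The group $Kh^{-j,-q}(L_r;\mathbb Z)$ vanishes unless $j\ge0$ and $q\le2r+b(j)$. If $j=2d^2$ with $0\le d\le r$, then the group with $q=2r+b(j)$ is $\mathbb Z$. If moreover $d<r$, the saddle $L_{r-1}\sqcup U\to L_r$ induces an isomorphism onto this group from bidegree $(-j,-q+1)$.

Call an $n$-arc bottom tangle *toric* if its closure is the coherently oriented link $T(n,-n)$ with all framings $-1$. Subtangles of toric tangles are toric.

For toric $T$, closing the double by $a$ gives the mirror of $L_{n-|a|}$ together with $|a|$ split unknots. The function $b$ is nondecreasing and jumps at each $j=2d^2>0$. Duality and universal coefficients therefore give the following at $h=t=0$, over $\mathbb Z$ or any field.

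**(R1)** $H^{j,q}\operatorname{Hom}(a,[T])=0$ unless $j\ge0$ and $q\le b(j)-|a|$.

**(R2)** If $j=2d^2$ and $n-|a|\ge d$, the group with $q=b(j)-|a|$ is free of rank one. If $n-|a|>d$, a saddle changing one $o$ to $c$ is an isomorphism between these extreme groups.

The values $b(0),\dots,b(8)$ are $0,0,4,4,6,6,8,8,12$. For $j>8$ we have $b(j)\le j+\sqrt{2j}<\frac43(j+1)$. Hence
$$b(j)\le\tfrac43(j+1),\quad\text{with equality only for }j=2,8.\tag{6}$$

By (R1), the undeformed homology vanishes for $j\le3$ and $q>4$. Filtering by powers of $(h,t)$ then shows that $H^{2,4}\operatorname{Hom}(\mathbf o,[T])$ is the same over $R$ as over $\mathbb Z$, namely $\mathbb Z$. From now on, $z$ denotes a generator. By (R2), $z_I$ is a generator for every nonempty $I$.

**Lemma 3.3.** For every $n$ there is a toric $T$ with $n$ arcs such that:

1. $[T]$ is homotopy equivalent to a bounded complex whose terms in degrees $\ge0$ are sums of shifted split matchings;
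2. $\rho(z^\#)=\pm n\chi$.

*Proof.* Let $\Theta$ be the right-handed full twist on the four alternately oriented strands of a block. It has eight negative and four positive crossings. Its complex lies in degrees $-8,\dots,4$, and the identity diagram occurs only in degree $-8$.

We claim that for $u\ge1$, the complex of $\Theta^u$ is equivalent to one with these properties:

- All terms lie in degrees at most $4$.
- The identity diagram occurs only in degree $-8u$.
- Diagrams with two through-strands occur only in degrees at most $6-2u$.

For the inductive step, multiply each term by $\Theta$ and simplify. A diagram without through-strands absorbs $\Theta$ by isotopy. On a diagram with two through-strands, $\Theta$ reduces to a full twist of those two strands. That twist lies in degrees $-2,\dots,0$ and has through-strands only in degree $-2$. The identity diagram contributes a copy of $\Theta$ shifted by $-8u$. This proves the claim.

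Take any toric tangle with $2n-1$ arcs, and insert $\Theta^u$ at each block. This is the double of a ribbon twist on the two ends of an arc, which does not change the framed closure. A term having a through-strand in any of the inserted twists lies in degree at most a constant minus $2u$. All other terms are split after delooping. For large $u$, property (1) therefore holds for this tangle and all its subtangles.

Write $\rho(z)=\sum\varepsilon_i\chi_i$. Each single arc is $U_{-1}$, so Lemma 3.2(1) and (3) give $\varepsilon_i=\pm1$. Some $n$ of these $2n-1$ signs agree. Let $T$ be the corresponding subtangle. Lemma 3.2(1) and (2) give property (2). ∎

Fix such a tangle $T$, with $n\ge3$.

**Lemma 3.4.** In any characteristic, $\operatorname{Cone}(z)$ is homotopy equivalent to a bounded complex $C$ that is split in degrees $\ge0$ and has no summand $\mathbf o\{4m\}$ in degree $2m$ for any $m\ge1$.

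*Proof.* Start from Lemma 3.3(1), and obtain $C$ by cancelling all isomorphism components of the differential of the cone. To count the remaining summands, set $h=t=0$.

**Step 1: a functor that counts copies of $\mathbf o$.** On one block, consider the following complexes, which begin in degree $0$:
$$\Omega'=[o\xrightarrow Sc\{1\}\xrightarrow Dc\{3\}\xrightarrow So\{4\}\xrightarrow Do\{6\}\xrightarrow Sc\{7\}\to\cdots],$$
$$\Omega=\operatorname{Tot}[\Omega'\xrightarrow x\Omega'\{2\}\xrightarrow x\Omega'\{4\}\to\cdots].$$
The first repeats every four steps with shift $\{6\}$. In the second, $x$ is the dot at the first endpoint.

Write $\mathsf m:F\to A$ for multiplication and $\delta:A\to F$ for comultiplication. Then
$$\operatorname{Hom}(\Omega',c)=[\cdots\to A\xrightarrow0A\xrightarrow\delta F\xrightarrow DF\xrightarrow{\mathsf m}A]$$
is exact, while
$$\operatorname{Hom}(\Omega',o)=[\cdots\to F\xrightarrow DF\xrightarrow{\mathsf m}A\xrightarrow0A\xrightarrow\delta F]$$
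has homology $\mathbb F[x]/x^2$, in degree $0$. Therefore $\operatorname{Hom}(\Omega,c)$ is exact, and $\operatorname{Hom}(\Omega,o)$ has homology $\mathbb F$ in bidegree $(0,0)$.

Put one copy of $\Omega$ on each block, and define $\hat H(X)=H\operatorname{Hom}(\Omega^{\boxtimes n},X)$. For bounded $X$, this Hom complex is finite-dimensional in each homological degree.

In positive degrees, $\hat H(C)$ depends only on the terms of $C$ in degrees $\ge0$. These terms are split, and the differential has no isomorphism components. So for $j\ge1$, the dimension of $\hat H^{j,q}(C)$ is the multiplicity of $\mathbf o\{q\}$ in $C^j$.

**Step 2: bounding $\hat H([T])$.** Filter by the homological degree of $\Omega^{\boxtimes n}$. By inspection, a term $a\{g\}$ in degree $i$ of that complex satisfies
$$g+|a|\ge\tfrac43i.$$
Equality holds only if each block contributes either $o$ in degree $0$ or $o\{4\}$ in degree $3$.

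Such a term contributes $H^{j,\,4m+g}\operatorname{Hom}(a,[T])$ to the first page in total bidegree $(2m,4m)$, where $j=2m+i$. If this group is nonzero, (R1) gives
$$b(j)\ge4m+g+|a|\ge\tfrac43(j+m).$$
For $m\ge1$, inequality (6) forces $m=1$ and $j\in\{2,8\}$, with equality throughout.

For $j=2$ we have $i=0$, and the contribution is spanned by $z$.

For $j=8$, exactly two blocks are in degree $3$ and all others are in degree $0$. By (R2), each pair of blocks contributes one line. The first differential has a component that moves one block of the pair from $o\{4\}$ to $c\{3\}$ by a saddle. This component is nonzero by (R2), since $n>2$. Its target determines the pair. Thus the first differential is injective on the sum of these lines.

It follows that $\hat H^{2,4}([T])$ is spanned by $z$, and that $\hat H^{2m,4m}([T])=0$ for $m\ge2$. The source of $z$ has $\hat H=\mathbb F$, in bidegree $(2,4)$. The long exact sequence of the cone now gives $\hat H^{2m,4m}(C)=0$ for all $m\ge1$. ∎

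**Proposition 3.5.** Let $J=T^\#$.

1. If $n\neq0$ in $\mathbb F$, then $Y\preceq M(J)$.
2. If $n=0$ in $\mathbb F$ and the characteristic is odd, then $M(J)\preceq A$.

*Proof.* Let $w=M(z^\#):A[-2]\{4\}\to M(J)$. In the derived category, $w$ is $\pm n\chi$. The class $\chi$ is nonzero in every characteristic, by (3).

(1) Write $Y$ as the cone of $\partial:P\to A[-2]\{4\}$, where $P$ is a bounded complex of free $F$-modules. The inclusion $A[-2]\{4\}\to Y$ represents $\pm\chi$, so $w\circ\partial=0$ in the derived category.

Since $P$ is bounded and free, $w\circ\partial$ is null-homotopic. Thus $w$ extends to a chain map $f:Y\to M(J)$. In the derived category, $f$ is a degree-zero endomorphism of $A$, hence a scalar. This scalar is nonzero because $w\ne0$. So $f$ is a quasi-isomorphism.

(2) Now $w=0$ in the derived category. So the isomorphism $M(J)\to A$ extends to a derived morphism $\operatorname{Cone}(w)\to A$. It suffices to represent this morphism by a chain map.

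The cone of $w$ is homotopy equivalent to $Z=M(C^\#)$, with $C$ as in Lemma 3.4. The matching $\mathbf o$ contributes $A$ to $Z$. Every other split matching becomes $c$ with some circles, and contributes a free $F$-module. So in positive degrees, $Z$ consists of free modules and shifts of $A$, with no $A\{4m\}$ in degree $2m$.

Here $A=\mathbb F[x]$, and applying $\operatorname{Hom}_F(-,A)$ to (3) gives differentials alternating between $0$ and $2x$. Hence for $i>0$, the degree-zero group $\operatorname{Ext}^i_F(A\{q\},A)$ vanishes unless $(i,q)=(2m,4m)$. It follows that $\operatorname{Ext}_F^i(Z^i,A)=0$ in quantum degree zero for all $i>0$.

Consider the spectral sequence with first page $\operatorname{Ext}_F^j(Z^i,A)$, which converges to the derived morphisms $Z\to A[j-i]$. In total bidegree $(0,0)$, only $\operatorname{Hom}_F(Z^0,A)$ contributes. So every derived morphism $Z\to A$ is represented by a chain map. ∎

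### 3.4 Proof of Theorem B

Take $n=p$, and put
$$J'=J\#J\#U_1,\qquad K_p=W^+(J').$$
Then $M(J')\simeq M(J)\otimes_AM(J)\otimes_AY^*$.

In characteristic $p'\neq p$, Proposition 3.5 gives $Y\simeq Y\otimes_AY\otimes_AY^*\preceq M(J')$. In characteristic $p$, it gives $M(J')\preceq Y^*$. Lemma 3.1 yields $s^{(p')}(K_p)=2$ and $s^{(p)}(K_p)=0$.

It remains to compute $\tau$. The framing of $J$ is $-n^2$, so the framing of $J'$ is $1-2n^2$. Both $J$ and $T(n,-(n-1))$ are obtained from $T(n,-n)$ by $n-1$ bands. Hence
$$2\tau(J)\ge-(n-1)(n-2)-2(n-1)=n-n^2.$$
So the framing of $J'$ is less than $2\tau(J')$. Hedden [He] proved that a positive Whitehead double has $\tau=1$ exactly under this condition. ∎

## 4. Proof of the Main Theorem

We use the following known values [HO, He, LZ]. Here $W_f$ is the positive Whitehead double of $T(2,3)$ with framing $f$.

| Knot | $2\tau$ | $s^{(0)}$ | $s^{(2)}$ |
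|---|---|---|---|
| $T(2,3)$ | 2 | 2 | 2 |
| $W_2$ | 0 | 2 | 2 |
| $W_3$ | 0 | 0 | 2 |

(1) Suppose $\sum a_\nu\nu=0$ is a finite relation among $2\tau$, the $s_N$, and the $s^{(p)}$ with $p$ prime. Evaluating on $T(2,3)$ gives $\sum a_\nu=0$. Consequently, if one invariant in the relation differs on some knot from a value shared by all the others, then its coefficient is zero.

Suppose some $s_N$ with $N\ge3$ has nonzero coefficient, and let $n$ be the largest such index. On the knot of Theorem A, all other invariants in the relation equal $e(\beta)-n+1$, while $s_n$ does not. This is a contradiction.

So the relation involves only $2\tau$ and Rasmussen invariants. The knots $K_p$ of Theorem B show that $s^{(p)}$ has coefficient zero for every odd $p$. The table shows that the remaining three coefficients vanish.

(2) Let $\mathbf e_p$ be the standard basis of $\bigoplus_p\mathbb Z$. The trefoil maps to $(1,0)$. For odd $p$, the knot $K_p$ maps to $(1,-\mathbf e_p)$. By Schütz's finiteness result, $W_3$ maps to $(0,\mathbf e_2+v)$, where $v$ is a finite combination of the $\mathbf e_p$ with $p$ odd. These elements generate the target. ∎
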